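\documentclass[12pt,a4paper]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{remark}{Remark}
\newtheorem{example}{Example}
\newcommand{\Px}{\mathbf P}
\newcommand{\Ex}{\mathbf E}
\newcommand{\EE}{\mathbb E}
\newcommand{\m}{\mathbf m}
\newcommand{\En}{\mathcal E}
\newcommand{\Hs}{\mathcal H}
\newcommand{\W}{\mathcal W}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\var}{Var}
\DeclareMathOperator{\sgn}{sgn}

\title{On the scaling limit of a planar Brownian particle surviving among moving traps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study a planar Brownian particle $X$ conditioned, under the annealed law, to survive until time $T$ among soft Brownian traps forming a Poisson system of density $\nu$. We prove that $\sqrt{2\pi\nu}\,X_{Tt}/\log T$, $t\in[0,1]$, converges as a random distribution modulo constants to a log-correlated Gaussian field, and we compute its covariance. No parameter is assumed to be small. Neither the limit nor the normalisation depends on the diffusivity of the particle or on the size and strength of the traps. The proof combines a variation formula for the survival probability with a stability inequality obtained by rotating the increments of the path.
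\end{abstract}

\section{Introduction}

A particle diffusing through a Poisson cloud of mobile traps is the basic model of the trapping reaction $A+B\to B$ \cite{BL,BB}. It also arises in the parabolic Anderson model \cite{DGRS} and in detection problems for mobile networks \cite{PSSS}. One would like to know how likely the particle is to survive for a long time $T$, and what its path looks like when it does.

For immobile traps both questions have been studied in depth. In the plane, the survivor fills a trap-free disc with radius of order $T^{1/4}$ \cite{Sz,Bo}. For mobile traps, the order of the logarithm of the survival probability $Z_T$ goes back to \cite{BL}. Bray and Blythe \cite{BB} found that in the plane, for standard Brownian traps of density $\nu$,
\[
-\log Z_T\sim 2\pi\nu T/\log T .
\]
Asymptotics of this kind were proved in \cite{DGRS} for random walks and in \cite{PSSS} for Brownian traps. See \cite{Ja} for a recent extension to inhomogeneous environments.

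Much less is known about the path. On $\mathbb Z$, Athreya, Drewitz and Sun \cite{ADS1} showed that the maximal displacement of the survivor lies between the orders $T^{1/3}$ and $T^{11/24+\eps}$. \"Oz \cite{Oz} proved subdiffusivity for the Brownian model on the line. Path behaviour in higher dimensions is among the open problems in the survey \cite{ADS2}. An invariance principle was later obtained in \cite{ADS3} for $d\ge6$ and a small killing rate. We know of no published result on the path in the plane.

In this paper we identify the scaling limit of the planar Brownian survivor among soft traps. Time averages of its path turn out to fluctuate on the scale $\log T$. The limit is the Gaussian field with action
\begin{equation}\label{action}
\pi\nu\iint_{0<s<t<1}\frac{|h_t-h_s|^2}{(t-s)^2}\,ds\,dt .
\end{equation}

Expression \eqref{action} comes from the second variation of the logarithm of the survival probability under smooth shifts of the path. This alone only shows that the path is the sum of the desired field and a remainder. The interaction is not convex, and the microscopic structure of the path could exert a macroscopic force that keeps the remainder large. The main work is to exclude this. We show that the remainder must be stable under slow rotations of the increments of the path, and that only constants are stable. Pairing two opposite rotations is a device from proofs of the Mermin--Wagner theorem \cite{Pf}. Our preliminary bounds on the path use Ising spins embedded by reflection, as in \cite{Wo,CP}, and the expansion behind the first Griffiths inequality \cite{Gr}.

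Section~\ref{s2} describes the model and Section~\ref{s3} presents the results. They are proved in Sections~\ref{s4} and~\ref{s5}. Two examples are given in Section~\ref{s6}.

\section{Assumptions and notation}\label{s2}

We identify $\mathbb R^2$ with $\mathbb C$, and write $z\cdot z'$ for the scalar product and $z^1$ for the first coordinate of $z$. Under $\Px$, the particle is $X=\sigma W$, where $\sigma>0$ and $W$ is a standard planar Brownian motion started at $0$. The traps are independent standard Brownian motions started from a Poisson process of intensity $\nu>0$. A trap at $y$ kills the particle at rate $V(y-X_t)$, where:
\begin{enumerate}
\item[(C1)] $V\ge0$ is a bounded non-increasing function of $|z|$;
\item[(C2)] $V(z)=0$ for $|z|\ge1$, and $v_0:=\int V(z)\,dz>0$.
\end{enumerate}
Any other radius of the support can be reduced to $1$ by Brownian scaling.

Let $\m$ be the $\sigma$-finite law of a standard Brownian motion $Y$ started from Lebesgue measure. For a continuous path $f$ and a set of times $I$, put
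\[
A_I:=\int_IV(Y_t-f_t)\,dt,\qquad \Phi_I(f):=\m(1-e^{-A_I})\le v_0|I|,\qquad \Phi:=\Phi_{[0,T]} .
\]
Thus $\Phi_I$ is the measure of the traps that have a \emph{mark} in $I$, if marks occur at rate $V(Y_t-f_t)$. It is subadditive in $I$ and invariant under isometries of the plane. Given $X$, the particle survives with probability $e^{-\nu\Phi(X)}$. The annealed law of the survivor is therefore
\[
d\Px_T:=Z_T^{-1}e^{-\nu\Phi(X)}\,d\Px,\qquad Z_T:=\Ex\,e^{-\nu\Phi(X)}.
\]
We set $\ell:=\log T$. An event holds \emph{with overwhelming probability} (w.o.p.) if its complement has $\Px_T$-probability $O(T^{-k})$ for every $k$. Positive constants $c,C$ may depend on $\nu,\sigma,V$.

Let $\Hs$ be the real space $H^{1/2}(0,1)$ modulo constants, with the squared norm
\[
\En(h):=\iint_{0<s<t<1}\frac{|h_t-h_s|^2}{(t-s)^2}\,ds\,dt .
\]
For $\epsilon\in(0,1/2)$, let $H^{-\epsilon}$ be the completion of $L^2(0,1)$ modulo constants in the norm $\|f\|_{-\epsilon}^2:=\sum_{k\ne0}|k|^{-2\epsilon}|\hat f_k|^2$, the $\hat f_k$ being Fourier coefficients. The space $\Hs$ embeds in the periodic Sobolev space of any order below $1/2$, so its embedding in $H^{-\epsilon}$ is Hilbert--Schmidt. Hence there is a centred Gaussian element $G$ of $H^{-\epsilon}$ with Cameron--Martin space $\Hs$.

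\section{Main results}\label{s3}

We start with an explicit description of $G$.

\begin{proposition}\label{pcov}
If a real function $\varphi$ has bounded variation and $\int_0^1\varphi=0$, then
\begin{equation}\label{cov}
\var\langle G,\varphi\rangle=\frac1{2\pi}\int_{\mathbb R}\biggl|\int_0^1\varphi(t)\Bigl(\frac t{1-t}\Bigr)^{i\xi}dt\biggr|^2\frac{d\xi}{\pi\xi\coth\pi\xi-1}.
\end{equation}
\end{proposition}

Our main result is the following limit theorem.

\begin{theorem}\label{main}
Let \textnormal{(C1)} and \textnormal{(C2)} hold, and let $\nu,\sigma>0$ and $\epsilon\in(0,1/2)$ be arbitrary. Under $\Px_T$, as $T\to\infty$,
\[
\Bigl(\frac{X_{Tt}}{\log T}\Bigr)_{t\in[0,1]}\ \Longrightarrow\ \frac{G^1+iG^2}{\sqrt{2\pi\nu}}\qquad\text{in }H^{-\epsilon},
\]
where $G^1$ and $G^2$ are independent copies of $G$.
\end{theorem}

A function $\varphi$ as in Proposition~\ref{pcov} defines a continuous functional on $H^{-\epsilon}$, so we obtain a central limit theorem for time averages.

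\begin{corollary}
For such $\varphi$, the $\Px_T$-law of $(T\log T)^{-1}\int_0^T\varphi(t/T)X_t\,dt$ converges to the centred normal law with covariance matrix $(2\pi\nu)^{-1}\var\langle G,\varphi\rangle$ times the identity.
\end{corollary}

The only a priori bound on the path needed for Theorem~\ref{main} is the following crude one.

\begin{proposition}\label{pconf}
For every $\gamma>0$, one has $\max_{t\le T}|X_t|\le T^\gamma$ w.o.p.
\end{proposition}

\begin{remark}
The field $G$ is not a function, so Theorem~\ref{main} makes no assertion about the position at a single time. The proof uses the boundedness of $V$ and the rotation invariance of the model. It does not cover hard traps or the lattice model.
\end{remark}

\section{Auxiliary results}\label{s4}

Lemmata~\ref{lrefl}--\ref{lsurv} lead to Proposition~\ref{pconf}. Lemmata~\ref{lvar}--\ref{lrigid} are used for Theorem~\ref{main}.

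Let $z^-$ be the mirror image of $z$ in the line $\{z^1=0\}$, and let $\hat z$ be the one of $z,z^-$ that lies in $\{z^1\ge0\}$. Let $f$ be a continuous path in this half-plane. Attach independent symmetric signs $\varsigma_j$ to the components of $\{t:f^1_t>0\}$, and let $f^\varsigma$ be obtained by reflecting $f$ on the components with sign $-1$. Put
\[
\bar V(t,z):=\tfrac12\bigl(V(z-f_t)+V(z-f_t^-)\bigr),\qquad V^\circ_t:=V(\hat Y_t-f_t)-V(\hat Y_t-f^-_t),
\]
and $\bar A_I:=\int_I\bar V(t,Y_t)\,dt$, $\bar A:=\bar A_{[0,T]}$. By (C1), $V^\circ\ge0$.

\begin{lemma}\label{lrefl}
Let $I_1<I_2$ be intervals, possibly single points, on which $f^1>0$. Let $\varsigma_1,\varsigma_2$ be the signs of the components containing them. Then
\[
\Ex_\varsigma\bigl[e^{-\nu\Phi(f^\varsigma)};\varsigma_1\ne\varsigma_2\bigr]\le e^{-2J}\,\Ex_\varsigma\bigl[e^{-\nu\Phi(f^\varsigma)};\varsigma_1=\varsigma_2\bigr],
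\]
where
\[
J:=\frac\nu4\int_{I_1}\!\int_{I_2}\m\bigl[e^{-\bar A}V^\circ_{t_1}V^\circ_{t_2};\,Y^1>0\text{ on }[t_1,t_2]\bigr]\,dt_2\,dt_1 .
\]
\end{lemma}

\begin{proof}
We may assume that the two components are distinct. Call a bounded function of $\varsigma$ \emph{ferromagnetic} if all its Walsh coefficients are non-negative. This class is closed under sums, products and exponentiation.

Under $\m$, given $\hat Y$, the signs of the excursions of $Y^1$ are independent and symmetric. Denote them by $-\varsigma'_k$. Let $V^\circ_{jk}$ be the integral of $V^\circ$ over the intersection of the $j$th component with the $k$th excursion interval. For the path $f^\varsigma$,
\[
e^{-A_{[0,T]}}=e^{-\bar A}\exp\Bigl\{\tfrac12\sum_{j,k}V^\circ_{jk}\varsigma_j\varsigma'_k\Bigr\}.
\]
Expand the exponential and average over $\varsigma'$. The result is ferromagnetic, and its coefficient of $\varsigma_1\varsigma_2$ is at least $\frac14e^{-\bar A}\sum_kV^\circ_{1k}V^\circ_{2k}$. Integrating over $\hat Y$, we see that $-\nu\Phi(f^\varsigma)-J\varsigma_1\varsigma_2$ is ferromagnetic up to an additive constant. Hence $e^{-\nu\Phi(f^\varsigma)}=e^{J\varsigma_1\varsigma_2}F(\varsigma)$ with $F$ ferromagnetic. The claim is the inequality $\Ex_\varsigma[F\varsigma_1\varsigma_2]\ge0$.
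\end{proof}

Let $\osc(r):=\max\{|X_t-X_s|:s,t\in[0,T],\,|t-s|\le r\}$.

\begin{lemma}\label{ldiff}
For every $\gamma>0$, w.o.p.\ $\osc(r)\le T^\gamma\sqrt r$ for all $r\ge1$.
\end{lemma}

\begin{proof}
Let $s<t<t'$. Under $\Px$, given the folded version of the path $X-X^1_t$, its excursion signs are independent and symmetric. Lemma~\ref{lrefl} with $I_1=\{s\}$ and $I_2=\{t'\}$ gives
\[
\Ex_T(X^1_t-X^1_s)^{2k-1}(X^1_{t'}-X^1_t)\le0 .
\]
Consider It\^o's formula for $(X^1_t-X^1_s)^{2k}$. The Riemann sums of its stochastic integral converge in $L^2(\Px)$, and so in $L^1(\Px_T)$. The integral therefore has non-positive $\Px_T$-mean. By induction on $k$,
\[
\Ex_T(X^1_t-X^1_s)^{2k}\le(2k-1)!!\,\sigma^{2k}(t-s)^k .
\]
The same holds for the second coordinate. Now use a union bound over integer times and Kolmogorov's chaining bound on unit intervals.
\end{proof}

\begin{lemma}\label{lsmall}
For every $\eps\in(0,1)$, w.o.p.\ $\Phi_I(X)\le\eps|I|$ for all intervals $I\subset[0,T]$ with $|I|\ge T^\eps$.
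\end{lemma}

\begin{proof}
First let $X$ be a bridge on an interval $I$ of length $l$, with displacement at most $l^{2/3}$. We claim that, for each $\delta>0$ and large $l$,
\begin{equation}\label{ld}
\Px^{\rm br}(\Phi_I>\delta l)\le e^{-c(\delta)l}.
\end{equation}
Fix $m$. The bridge is $\sigma W$ plus a linear function, whose slope exceeds $1/m$ with exponentially small probability. Split $I$ into blocks $I_j$ of length $m$. The variables $\sup_{|a|\le1/m}\Phi_{I_j}(\sigma W+at)$ are i.i.d.\ and bounded. Their mean is at most the mean area of the sausage of radius $2$ around $Y-\sigma W$ up to time $m$, which is $o(m)$ \cite{Sp}. For large $m$, Hoeffding's inequality gives \eqref{ld}.

Now condition $\Px_T$ on the path outside $I$. The conditional law is a bridge law weighted by $e^{-\nu\Xi}$, where $\Xi:=\Phi-\Phi_{[0,T]\setminus I}\in[0,\Phi_I]$. If the displacement is at most $l^{2/3}$, the conditional probability of $\{\Phi_I>\eps l/3\}$ is thus at most $2e^{\nu\delta l-c(\eps/3)l}$. This is exponentially small when $\delta$ is small. Apply this bound, Lemma~\ref{ldiff} and subadditivity to a partition of $[0,T]$ into intervals of equal length $l\in[T^\eps/2,T^\eps]$.
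\end{proof}

The next lemma will bound $J$ from below.

\begin{lemma}\label{lsurv}
For every $\gamma\in(0,1)$ there is an $\eps>0$ such that the following holds for large $T$. Suppose that
\begin{equation}\label{sparse}
\m(1-e^{-\bar A_I})\le2\eps|I|\quad\text{for all intervals }I\subset[0,T]\text{ with }|I|\ge T^\eps .
\end{equation}
If $l:=t_2-t_1\ge T^\gamma$, $|z_1-z_2|\le10\sqrt l$ and $z_1^1,z_2^1\ge\varrho>0$, then
\[
\m\bigl[e^{-\bar A};\,Y_{t_1}\in dz_1,\ Y_{t_2}\in dz_2,\ Y^1>0\text{ on }[t_1,t_2]\bigr]\ge T^{-\gamma/4}\,\frac{\min(1,\varrho^2/l)}{l}\,dz_1\,dz_2 .
\]
\end{lemma}

\begin{proof}
Set $\bar V=0$ outside $[0,T]$. Let $Z$ start from $z_1$ at time $t_1$, and measure time from $t_1$. We take $Z$ to be either a Brownian motion or its Doob transform by the function $z^1$, whose first coordinate is a three-dimensional Bessel process. In both cases the transition density over time $\tau$ is at most $C/\tau$. In this proof $c$ and $C$ do not depend on $\eps$.

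Choose $\tau_k=2^k\tau_0$ with $\tau_0\in[1,2)$ and $\tau_m=l/2$ for some $m$. Let $S_k$ be the probability that $Z$, killed at rate $\bar V$, survives until $\tau_k$. By Jensen's inequality, $S_k\ge2^{-C_1(k+1)}$ for some $C_1\ge1$.

We improve this by a recursion like that in the Lov\'asz local lemma. From any starting point $y$, the law of $Z$ on $[\tau,3\tau]$ has a density with respect to $\m$ which is at most $C\tau^{-1}(1+|Y_{3\tau}-Y_\tau|/\sqrt\tau)$. For the Doob transform this holds because the half-plane heat kernel satisfies
\[
p^+_\tau(y,y')\,y'^1/y^1\le C/\tau,\qquad p^+_\tau(y,y')/y^1\le C\tau^{-3/2}.
\]
By the Cauchy--Schwarz inequality, \eqref{sparse} and $1-e^{-\bar A_I}\le\bar A_I$, the probability of killing in such an interval is at most $C\sqrt\eps$ once $\tau\ge T^\eps$. With $k_1:=\lceil\log_2T^\eps\rceil+1$, the Markov property at $\tau_{k-2}$ gives
\[
S_k\ge S_{k-1}-C\sqrt\eps\,S_{k-2},\qquad k>k_1 .
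\]
Since $S_{2k_1}\ge2^{-3C_1k_1}$, some $k_0\in(k_1,2k_1]$ satisfies $S_{k_0}\ge2^{-3C_1}S_{k_0-1}$. For small $\eps$, induction now yields
\begin{equation}\label{rec}
S_k\ge(1-C\sqrt\eps)S_{k-1}\quad(k>k_0),\qquad S_k\ge T^{-C\sqrt\eps}\quad(\tau_k\le2T).
\end{equation}

Now let $Z$ be the Doob transform. Summing its increments and using \eqref{rec}, we get, for $\eps$ small in terms of $\gamma$,
\[
\Ex\bigl[|Z_{\tau_{m-2}}-z_1|;\text{survival}\bigr]\le2\sqrt{\tau_{k_0}}+2\sum_{k_0<k\le m-2}\sqrt{\tau_k}\,S_{k-1}\le C\sqrt l\,S_{m-2}.
\]
So half of the mass surviving at $\tau_{m-2}$ lies within $C\sqrt l$ of $z_1$. Let $\mathsf B$ be the square with side $\sqrt l$ and centre $z_1+2\sqrt l$. Without further killing, this mass would have density at least $cS_{m-2}/l$ on $\mathsf B$ at time $\tau_m$. Killing removes a total mass of at most $C\sqrt\eps S_{m-2}$. Hence the surviving density is at least $cT^{-C\sqrt\eps}/l$ on two thirds of $\mathsf B$.

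The same is true, with the same square, for the process run backwards from $(t_2,z_2)$. On $\mathsf B$, undoing each Doob transform costs a factor of at least $c\min(1,\varrho/\sqrt l)$. Integrate the product of the two densities over $\mathsf B$. Finally, apply \eqref{rec} to the Brownian motions before $t_1$ and after $t_2$, and take $\eps$ small.
\end{proof}

We turn to the effect of moving the path $f$. Define the forward and backward killing densities
\begin{align*}
\rho(s,z)&:=V(z-f_s)\,u(s,z),& u(s,z)&:=\m(e^{-A_{[0,s]}}\mid Y_s=z),\\
\rho^*(t,z)&:=V(z-f_t)\,u^*(t,z),& u^*(t,z)&:=\m(e^{-A_{[t,T]}}\mid Y_t=z).
\end{align*}
Both have total mass $\Phi(f)$ and are supported by the \emph{tube} $\{(t,z):|z-f_t|\le1\}$. Let $p_t$ be the planar heat kernel.

\begin{lemma}\label{lvar}
Let $g_t$ be isometries of the plane depending continuously on $t$, and put
\[
\zeta(s,z,t,z'):=\frac{|g_tz'-g_sz|^2-|z'-z|^2}{2(t-s)} .
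\]
Suppose that $|\zeta|\le B/T\le1$ for all pairs of points of the tube. Then the path $(gf)_t:=g_tf_t$ satisfies
\[
\Phi(gf)-\Phi(f)=\int_{s<t}\zeta\,\rho(s,z)\,p_{t-s}(z'-z)\,\rho^*(t,z')\,dz\,dz'\,ds\,dt+O(B^2\ell^2/T).
\]
\end{lemma}

\begin{remark}
Representing a variation through the product of a forward and a backward factor is familiar from Hadamard's formula. For non-crossing probabilities of one-dimensional diffusions, such a representation was obtained in \cite{LB}.
\end{remark}

\begin{proof}[Proof of Lemma~\ref{lvar}]
Let $P$ and $P^g$ be the space-time operators with kernels $p_{t-s}(z'-z)$ and $e^{-\zeta}p_{t-s}(z'-z)$, $s<t$. Write $V$ for multiplication by $V(z-f_t)$, so that $PV1\le C\ell$. Let $u^g(t,z)$ be the function $u$ of the path $gf$, evaluated at $(t,g_tz)$. As $V$ is radial, Duhamel's formula gives
\[
1=u+PVu=u^g+P^gVu^g=u^*+P^*\rho^* .
\]
Insert the last two representations of $1$ into $\Phi(f)=\langle\rho^*,1\rangle$ and $\Phi(gf)=\langle1,Vu^g\rangle$, respectively. This gives
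\begin{equation}\label{had}
\Phi(gf)-\Phi(f)=\langle\rho^*,(P-P^g)Vu^g\rangle .
\end{equation}
Moreover, $(1+PV)(u^g-u)=(P-P^g)Vu^g$, which is $O(B\ell/T)$ on the tube. One has $(1+PV)^{-1}=1-P^VV$, where $P^V$ is the operator with the killed heat kernel and $P^VV1\le1$. Hence $u^g-u=O(B\ell/T)$ on the tube. It remains to replace $u^g$ by $u$ and $1-e^{-\zeta}$ by $\zeta$ in \eqref{had}.
\end{proof}

The next lemma explains why the limit is universal.

\begin{lemma}\label{lrate}
Let $2\le B=T^{o(1)}$. Uniformly over paths with $|f|\le B$ and intervals $I\subset[0,T]$ with $|I|\ge T/B$,
\[
\int_I\!\int\rho\,dz\,dt=(2\pi+o(1))\frac{|I|}\ell,\qquad\int_I\!\int\rho^*\,dz\,dt=(2\pi+o(1))\frac{|I|}\ell .
\]
\end{lemma}

\begin{proof}
Extend $f$ by constants outside $[0,T]$. A trap started in the tube has $(v_0/2\pi+o(1))\ell$ marks on average, over any time span between $|I|/\ell$ and $2T$. Count the marks in $I$, and then those in $I$ prolonged by $|I|/\ell$, by decomposing at the first mark in $I$. This gives
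\[
v_0|I|\le\Phi_I\cdot(v_0/2\pi+o(1))\ell,\qquad v_0|I|(1+1/\ell)\ge\Phi_I\cdot(v_0/2\pi-o(1))\ell .
\]
So $\Phi_I=(2\pi+o(1))|I|/\ell$.

A trap started at $z$ with $|z|^2\ge|I|/\ell^2$ has on average $O(\log(2+T/|z|^2))=o(\ell)$ marks in time $2T$. By the same decomposition, it is marked within time $T$ with probability $o(1)$. Reversing time, we get $u(\inf I,z)=1-o(1)$ for such $z$. Now $\int_I\int\rho$ is the measure of the traps marked in $I$ but not earlier. It therefore lies between $(1-o(1))\Phi_I-\pi|I|/\ell^2$ and $\Phi_I$. The claim for $\rho^*$ follows by time reversal.
\end{proof}

Our last lemma is a rigidity statement, and it needs some notation. Fix a smooth odd function $\vartheta$ supported in $(-1,1)$ with $\int\vartheta^2=1$. Given $t_0$ and $b>0$, put $\theta_t:=\vartheta((t-t_0)/b)$ and, for $s<t$,
\[
k_0:=\frac{(\theta_t-\theta_s)^2}{(t-s)^2},\qquad k_1:=\int_s^t\frac{(\theta_t-\theta_v)\theta_v}{b(t-s)^2}\,dv,\qquad k_2:=\int_s^t\frac{(\theta_v-\theta_s)\theta_v}{b(t-s)^2}\,dv .
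\]
Let $D$ be an open interval, possibly unbounded, and let $\lambda,\lambda^*$ be measures on $D$. Let $\mu,\mu^*$ be additive functions of bounded subintervals of $D$, with values in a real Hilbert space. All four are extended by zero outside $D$. Writing $\langle k,\cdot\otimes\cdot\rangle$ for integration over $\{s<t\}$, we define
\begin{equation}\label{LG}
\begin{aligned}
L(t_0,b)&:=\langle k_1,\lambda\otimes\mu^*\rangle+\langle k_2,\mu\otimes\lambda^*\rangle-\bar\mu\,\langle k_1+k_2,\lambda\otimes\lambda^*\rangle,\\
\Gamma(t_0,b)&:=\langle k_0,(\mu-\bar\mu\lambda)\otimes(\mu^*-\bar\mu\lambda^*)\rangle,\qquad\qquad \bar\mu:=b^{-1}\textstyle\int\theta^2\,d\mu .
\end{aligned}
\end{equation}
The product in $\Gamma$ is the scalar product.

We use these expressions when $\lambda,\lambda^*$ are close to Lebesgue measure and
\begin{equation}\label{hol}
\|\mu(I)\|+\|\mu^*(I)\|\le|I|^{1-\eta}\quad\text{for all }I,
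\end{equation}
where $0<\eta\le1/12$. They are then defined and estimated as follows. By integration by parts, $\int_IF\,d\mu$ is a signed mixture of values $\mu(I')$, $I'\subset I$, with total variation at most $\sup_I|F|+\operatorname{var}_IF$. Likewise, the integral of $k$ over a rectangle $I\times I'$ is a mixture of products of such values, with total variation at most
\[
\sum_{i,j\in\{0,1\}}|I|^i|I'|^j\sup|\partial_s^i\partial_t^jk| .
\]
Scale so that $(t_0,b)=(0,1)$. Our kernels are smooth up to the diagonal, vanish unless $[s,t]$ meets $[-1,1]$, and satisfy
\[
|\partial_s^i\partial_t^jk|\le C(1+t-s)^{-2}(1+|s|)^{-i}(1+|t|)^{-j}.
\]
Moreover, $k_0$ and $k_1+k_2$ vanish unless $s$ or $t$ lies in $[-1,1]$. Split the triangle $\{-1\le s<t\le1\}$ into $2^j$ squares of side $2^{-j}$, $j\ge0$. Split the rest of the support into products of the intervals $[-1,1]$ and $\pm[2^j,2^{j+1}]$. Every term in \eqref{LG} becomes a geometrically convergent series. We call this the \emph{dyadic estimate}.

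\begin{lemma}\label{lrigid}
For every $C_0$ there is an $\eta\in(0,1/12]$ with the following property. Let $\lambda=\lambda^*$ be Lebesgue measure on $D$, let \eqref{hol} hold, and suppose that
\begin{equation}\label{stable}
\|L(t_0,b)\|^2\le C_0\,\Gamma(t_0,b)\quad\text{whenever }[t_0-b,t_0+b]\subset D .
\end{equation}
Then $\mu=\mu^*=a\lambda$ for a constant vector $a$.
\end{lemma}

\begin{proof}
\textbf{Step 1: localisation.} For $(t_0,b)=(0,1)$, put
\[
q(t):=\int_{-\infty}^tk_1(s,t)\,ds,\qquad q_0(t):=\int_{-\infty}^t(\vartheta_v-\vartheta_t)\vartheta_v\,dv .
\]
Both functions are smooth and vanish for $t\le-1$. For $t\ge1$ we have $q_0(t)=1$ and $q(t)=-\int\vartheta_v^2(t-v)^{-1}dv$. Since $\vartheta$ is odd, $k_2(s,t)=-k_1(-t,-s)$. In particular, $k_1+k_2$ has zero integral over the whole half-plane $\{s<t\}$. So if $D=(d_-,d_+)$ and $b\to0$, then locally uniformly in $t_0$,
\begin{multline}\label{Lform}
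L=\int\Bigl[\frac1bq\Bigl(\frac{t-t_0}b\Bigr)+\frac{q_0((t-t_0)/b)}{t-d_-}\Bigr]\mu^*(dt)\\
-\int\Bigl[\frac1bq\Bigl(\frac{t_0-t}b\Bigr)+\frac{q_0((t_0-t)/b)}{d_+-t}\Bigr]\mu(dt)+O(b^{1-\eta}).
\end{multline}
For $D=\mathbb R$, the terms with $q_0$ and the error term are absent.

Fix $\chi\in C_c^\infty(D)$. Let $L^\chi,\Gamma^\chi$ be the expressions \eqref{LG} for $(\chi\mu,\chi\mu^*)$ and Lebesgue measure on all of $\mathbb R$. Below, $C_\chi$ may depend on $\chi,D,\eta$, whereas $c,C$ depend only on $\vartheta$ and $C_0$. For small $b$,
\begin{equation}\label{comm}
\int\|L^\chi-\chi(t_0)L\|^2dt_0\le C_\chi,\qquad\int|\Gamma^\chi-\chi(t_0)^2\Gamma|\,dt_0\le C_\chi b^{1/2}.
\end{equation}

For the first bound, note that the terms with $q_0$ in \eqref{Lform} are bounded. The functions $b^{-1}q(\pm(t-t_0)/b)(\chi(t)-\chi(t_0))$ have supremum and variation bounded uniformly in $b$. They are $O(1/|t|)$ at infinity, with derivative $O(t^{-2})$. When $t_0$ is far from the support of $\chi$, they live on that support and are $O(1/|t_0|)$ in $C^1$.

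For the second bound, only $t_0$ near the support of $\chi$ contribute. Write $\chi\mu=\chi(t_0)\mu+(\chi-\chi(t_0))\mu$, and similarly for $\mu^*$. Rescale to $(t_0,b)=(0,1)$, which multiplies the right-hand side of \eqref{hol} by $b^{-\eta}$. On $[-r,r]$, $r\ge1$, the factor $\chi-\chi(t_0)$ has supremum and variation $O((br)^{3/4})$. By the dyadic estimate, the terms containing it total $O(b^{3/4-2\eta})$. Replacing Lebesgue measure on $\mathbb R$ by that on $D$ costs $O(b^{1-2\eta})$. This proves \eqref{comm}.

Combining \eqref{stable} and \eqref{comm}, we get
\begin{equation}\label{stloc}
\int\|L^\chi\|^2dt_0\le2C_0\int\Gamma^\chi dt_0+C_\chi .
\end{equation}

\textbf{Step 2: summation over scales.} Let $y(p),y^*(p)$ be the Fourier transforms of $\chi\mu,\chi\mu^*$, and put $e:=\|y\|^2+\|y^*\|^2$. Plancherel's theorem, applied to $t\mapsto(\chi\mu)([t,t+2^{-j}])$ and its analogue for $\mu^*$, gives
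\begin{equation}\label{grow}
\int_{|p|\le2^j}e\,dp\le C_\chi2^{2\eta j}.
\end{equation}
For $|\xi|\le1$,
\[
\int q(t)e^{i\xi t}dt=\log|\xi|+c_1-\tfrac{i\pi}2\sgn\xi+O(|\xi|^{1/2})
\]
with a constant $c_1$. So for $|bp|\le1$ the Fourier transform of $L^\chi$ in $t_0$ equals
\[
\mathcal L_b(p)+O(|bp|^{1/2}e^{1/2}),\qquad\mathcal L_b(p):=(\log|bp|+c_1)(y^*-y)-\tfrac{i\pi}2\sgn p\,(y^*+y).
\]
Next, with $\xi=bp$, $\tau(\xi):=\int\vartheta_v^2e^{i\xi v}dv$ and $k_0$ taken at $(t_0,b)=(0,1)$,
\[
\int\Gamma^\chi dt_0=\frac1{2\pi}\int dp\iint_{s<t}k_0(s,t)\,\bigl\langle(e^{i\xi s}-\tau(\xi))y,\ e^{i\xi t}y^*-\tau(\xi)y\bigr\rangle\,ds\,dt .
\]
For $|\xi|\le1$ we have $|e^{i\xi s}-\tau(\xi)|\le C|\xi|^{1/2}(1+|s|)^{1/2}$. For $|\xi|\ge1$, both $\tau(\xi)$ and $\iint k_0e^{i\xi(t-s)}$ are $O(1/|\xi|)$. Thus
\begin{equation}\label{Gb}
\Bigl|\int\Gamma^\chi dt_0\Bigr|\le C\int\varpi(bp)\,e\,dp,\qquad\varpi(\xi):=\min(|\xi|^{1/2},|\xi|^{-1/2}).
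\end{equation}
(These formulae are immediate for smooth densities. They extend by mollification, using \eqref{grow} and the dyadic estimate.) From \eqref{stloc} we obtain, for all $k\ge0$,
\begin{equation}\label{scale}
\int_{1<|p|\le2^k}\|\mathcal L_{2^{-k}}\|^2dp\le C\int_{|p|>1}\varpi(2^{-k}p)\,e\,dp+C_\chi .
\end{equation}

Fix $m\ge1$, multiply \eqref{scale} by $w_k:=2^{-3\eta(k-m)^+}$ and sum over $k$. Consider a frequency with $2^{j-1}<|p|\le2^j$. On the right, $e(p)$ receives weight at most $Cw_j$. On the left, keep only the $H_j:=(m-j)^++\lfloor1/(3\eta)\rfloor$ values of $k$ starting from $j$. For these, $w_k\ge w_j/2$. Since $\mathcal L_{2^{-k}}$ is affine in $k$ with slope $-(y^*-y)\log2$, they contribute at least
\[
c\,w_jH_j\bigl(e+H_j^2\|y^*-y\|^2\bigr).
\]
Choose $\eta$ so small that $c\lfloor1/(3\eta)\rfloor\ge2C$. The integral on the right is finite by \eqref{grow}, so it can be absorbed into the left-hand side. What remains on the right is at most $C_\chi m$. Keeping only $j\le m/2$, we find for even $m$ that
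\[
\int_{1<|p|\le2^{m/2}}\bigl(e+m^2\|y^*-y\|^2\bigr)dp\le C_\chi .
\]
Let $m\to\infty$. Then $e$ is integrable, and $y=y^*$ by analyticity. As $\chi$ is arbitrary, $\mu=\mu^*$. Moreover, the right-hand side of \eqref{Gb} now tends to $0$ as $b\to0$. By \eqref{comm} and \eqref{stable}, $L(\cdot,b)\to0$ in $L^2_{\rm loc}(D)$.

\textbf{Step 3: a Liouville argument.} Integrate \eqref{Lform} against $\varphi(t_0)$, where $\varphi\in C_c^\infty(D)$, and let $h$ be a primitive of $\varphi$. The function $q(t)-q(-t)$ is odd and equals $-1/t+O(t^{-2})$ at infinity. So as $b\to0$, the function integrated against $\mu$ converges in $C^1$, with uniform tail bounds, to $-\Lambda h$, where
\[
\Lambda h(t):={\rm p.v.}\!\int\frac{\varphi(s)\,ds}{t-s}-\frac{h(t)-h(d_-)}{t-d_-}+\frac{h(d_+)-h(t)}{d_+-t}={\rm p.v.}\!\int_D\frac{h(t)-h(s)}{(t-s)^2}\,ds .
\]
Hence $\int\Lambda h\,d\mu=0$.

If $D=\mathbb R$, this identity extends to Schwartz functions $\varphi$. It shows that the Fourier transform of $\mu$ is supported at $0$. Then $\mu$ has a polynomial density, which vanishes by \eqref{hol}.

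Otherwise, map $D$ onto $(0,\infty)$ by a M\"obius transformation and take the logarithm. In the new coordinate $r$,
\begin{equation}\label{mob}
\frac{ds\,dt}{(t-s)^2}=\frac{dr\,dr'}{4\sinh^2((r-r')/2)}=\sum_{j\ge1}je^{-j|r-r'|}\,dr\,dr' .
\end{equation}
Thus $\Lambda$ becomes the Fourier multiplier $\xi^2\hat{\mathsf k}(\xi)$, where
\begin{equation}\label{symb}
\mathsf k(r):=\sum_{j\ge1}\frac{e^{-j|r|}}j,\qquad\hat{\mathsf k}(\xi)=\sum_{j\ge1}\frac2{j^2+\xi^2}=\frac{\pi\xi\coth\pi\xi-1}{\xi^2}.
\end{equation}
The distribution $\tilde\mu:=|dr/dt|\,\mu$ satisfies $\int(\mathsf k*\varphi)'d\tilde\mu=0$ for all $\varphi\in C_c^\infty(\mathbb R)$. By \eqref{hol}, $\|\tilde\mu(I)\|=O(e^{\eta|r|})$ for $I\subset[r-1,r+1]$. So the identity extends to all $\varphi$ that are $O(e^{-|r|/2})$ together with their derivatives. In the strip $|\operatorname{Im}\xi|\le1/2$ we have $\operatorname{Re}\hat{\mathsf k}(\xi)\ge c(1+|\xi|)^{-2}$. Therefore every element of $C_c^\infty(\mathbb R)$ equals $\mathsf k*\varphi$ for such a $\varphi$. It follows that $\tilde\mu$ has a constant density in $r$, that is, $\mu=a\lambda$.
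\end{proof}

\section{Proofs of main results}\label{s5}

\begin{proof}[Proof of Proposition~\ref{pcov}]
The variance is the squared norm of the functional $h\mapsto\int\varphi h$ on $\Hs$. Pass to the coordinate $r=\log(t/(1-t))$. By \eqref{mob} and \eqref{symb}, $\En$ is the quadratic form of the multiplier $\pi\xi\coth\pi\xi-1$. Formula \eqref{cov} is the dual norm.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pconf}]
Fix $\gamma\in(0,1/2)$ and take $\eps$ from Lemma~\ref{lsurv}. Let $\mathcal G$ be the event in Lemma~\ref{lsmall}. Consider times $s<t$ with $r:=t-s\ge T^{2\gamma}$. Let $I_1,I_2$ be the first and last subintervals of $[s,t]$ of length $rT^{-\gamma/4}$, and let $O$ be the larger of the diameters of $X(I_1)$ and $X(I_2)$. We claim that, for $T^\gamma\le d\le\sqrt r$ and $24d\le\varrho\le T$,
\begin{equation}\label{step}
\Px_T\bigl(\varrho<|X_t-X_s|\le2\varrho,\ O\le d,\ \mathcal G\bigr)\le CT^2e^{-T^\gamma}.
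\end{equation}

Let $a\in\mathbb R$ be distributed according to Lebesgue measure, and let $f$ be the folded version of $X+a$. Under $da\otimes\Px$, given $f$, the excursion signs are independent and symmetric. Let $E$ be the event that $f$ satisfies \eqref{sparse}, has diameter at most $d$ on each of $I_1,I_2$, and
\[
|f_t-f_s|\le2d,\qquad\varrho/4\le f^1_s\le2\varrho .
\]
On $E$ we have $f^1\ge\varrho/8$ on $I_1\cup I_2$, so $V^\circ=V(\hat Y-f)$ there. Lemma~\ref{lsurv} gives
\[
J\ge c\,(rT^{-\gamma/4})^2\,T^{-\gamma/4}\,r^{-1}\min(1,\varrho^2/r)\ge T^\gamma .
\]
The $(da\otimes\Px_T)$-measure of $E$ is at most $4\varrho$. By Lemma~\ref{lrefl}, the part of $E$ where the signs at $s$ and $t$ differ has measure at most $4\varrho e^{-T^\gamma}$.

This part contains the intersection of the event in \eqref{step} with
\[
\{|\operatorname{Im}(X_t-X_s)|\le d\}\cap\{|2a+X^1_s+X^1_t|\le d\}.
\]
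The event in \eqref{step} is rotation invariant, so the first restriction retains a fraction at least $cd/\varrho$ of it. The second holds for an interval of values of $a$ of length $d$. This proves \eqref{step}.

Put $r_j:=T^{2\gamma+j\gamma/4}$ and $d_j:=30^jT^{2\gamma}$. We show by induction that $\osc(r_j)\le d_j$ w.o.p. For $j=0$ this follows from Lemma~\ref{ldiff}. Let $s,t$ be integers with $r\in(r_{j-1},r_j]$. By the induction hypothesis and Lemma~\ref{ldiff}, w.o.p.\ $O\le d:=\min(d_{j-1},\sqrt r)$ and $|X_t-X_s|\le T$ for all such pairs. Summing \eqref{step} over dyadic $\varrho$ and over the pairs, we get $|X_t-X_s|\le24d_{j-1}$ w.o.p. Hence $\osc(r_j)\le24d_{j-1}+2\osc(1)\le d_j$.

After at most $4/\gamma$ steps we obtain $\osc(T)=O(T^{2\gamma})$ w.o.p. Since $\gamma$ is arbitrary, the proposition follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
Write $x_t:=X_{Tt}/\ell$ and $\beta:=2\pi\nu$, and regard $\Phi$ as a functional of $x$. By Proposition~\ref{pconf}, we can choose a number $K$ and an integer $n$, both depending on $T$, such that
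\[
\Px_T(\|x\|_\infty>K)\le T^{-2},\qquad\ell\le K=n^{o(1)},\qquad n=T^{o(1)}.
\]

\textbf{Step 1: integrating out shifts.} Divide $[0,1]$ into $n$ equal blocks. Let $\Hs_n$ consist of the continuous complex functions $h$ with $h_0=0$ that are linear on the first half and constant on the second half of each block. Let $\Theta_n$ consist of the continuous real functions $\theta$ with $|\dot\theta|\le n$ that are constant on the first halves and linear on the second halves.

Write $x=w+h$, where $h\in\Hs_n$ and $w$ has zero increment over each first half. Under $\Px$, the parts $w$ and $h$ are independent. For $\theta\in\Theta_n$ put
\[
U:=e^{i\theta},\qquad w^\theta_t:=\int_0^tU\,dw=U_tw_t-\int_0^t\dot U_vw_v\,dv .
\]
Rotating increments preserves Wiener measure and the decomposition $x=w+h$. So $w^\theta$ and $w$ have the same law under $\Px$.

Fix $w$ with $\|w\|_\infty\le3nK$. Let $\rho,\rho^*$ be the killing densities of the corresponding unscaled path. Let $\alpha,\alpha^*$ be the images of $\frac\ell{2\pi T}\rho\,dt\,dz$ and $\frac\ell{2\pi T}\rho^*dt\,dz$ under $(t,z)\mapsto(t/T,z/\ell)$. Their time marginals $\lambda,\lambda^*$ have densities at most $C\ell$. By Lemma~\ref{lrate}, uniformly in $w$,
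\begin{equation}\label{flat}
\lambda(I),\ \lambda^*(I)=(1+o(1))|I|\qquad\text{for }|I|\ge n^{-10}.
\end{equation}
On $\{s<t\}$ define
\[
\Pi:=\frac\beta{(t-s)^2}\exp\Bigl\{-\frac{\ell^2|z'-z|^2}{2T(t-s)}\Bigr\}\alpha(ds,dz)\,\alpha^*(dt,dz'),\qquad Q(h):=\int|h_t-h_s|^2d\Pi .
\]
The bound $PV1\le C\ell$ gives $\int(t-s)\,d\Pi\le C\ell^3$. The measures $(t-s)^2\Pi$ and $\beta\alpha\otimes\alpha^*$ differ on $\{s<t\}$ by $O(T^{-1/2})$ in total variation.

For $h\in\Hs_n$ one has $\|\dot h\|_\infty^2\le8n^2\En(h)$. Discard the strip $\{t-s\le n^{-4}\}$ and apply \eqref{flat} on squares of side $n^{-10}$. This gives $Q(h)=(\beta+o(1))\En(h)+O(n^{-3})\|\dot h\|_\infty^2$, and so
\begin{equation}\label{QE}
Q=(\beta+o(1))\En\quad\text{on }\Hs_n,\text{ uniformly in }w .
\end{equation}

The isometries $g_tz:=U_t(z-w_t)+w^\theta_t+h_t$ take $w$ to $w^\theta+h$. On the box $\mathcal B:=\{h\in\Hs_n:\|\dot h\|_\infty\le n^{10}\}$, Lemma~\ref{lvar} applies with $B=T^{o(1)}$ and gives
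\[
\nu\Phi(w^\theta+h)-\nu\Phi(w)=E(\theta,h)+O(T^{-1/2}),\quad E(\theta,h):=\frac12\int\bigl(|g_tz'-g_sz|^2-|z'-z|^2\bigr)d\Pi .
\]
As a function of $h$, $E(\theta,h)$ is a quadratic polynomial. Its quadratic part is $Q/2$ for every $\theta$, and its linear part is bounded by $n^3\|\dot h\|_\infty$. Let $h(\theta)$ be its minimiser on $\Hs_n$; the slopes of $h(\theta)$ are then $O(n^5)$. Put
\[
S(\theta):=E(\theta,h(\theta))-E(0,h(0)),\qquad R^\theta:=w^\theta+h(\theta),\qquad R:=R^0 .
\]
Let $G_w$ be the Gaussian vector in $\Hs_n$ with density proportional to $e^{-Q/2}$, and let $\Ex'$ denote expectation over $G_w$. The slopes of $G_w$ have variance $O(n^2)$, so $h(\theta)+G_w\in\mathcal B$ with probability $1-O(1/T)$. The $\Px$-density of $h$ is constant on $\mathcal B$ up to a factor $1+O(T^{-1/2})$. Thus, for measurable $F$ with values in $[0,1]$,
\begin{equation}\label{fibre}
\int_{\mathcal B}F(w^\theta+h)\,e^{-\nu\Phi(w^\theta+h)}\,\Px(dh)=Z(w)\,e^{-S(\theta)}\bigl(\Ex'F(R^\theta+G_w)+O(T^{-1/2})\bigr),
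\end{equation}
where $Z(w)$ depends on neither $\theta$ nor $F$.

Call $w$ \emph{good} if $\Px_T(\|x\|_\infty>K\mid w)\le1/T$. This has $\Px_T$-probability at least $1-1/T$. Let $\EE$ be the $\Px_T$-expectation conditioned on $w$ being good. A good $w$ satisfies $\|w\|_\infty\le3nK$, and $\mathcal B$ carries all but $1/T$ of the conditional mass. By \eqref{fibre} with $\theta=0$, the event $\|R+G_w\|_\infty\le K$ has probability greater than $1/2$. Since $G_w$ is symmetric, $\|R\|_\infty\le K$.

Now substitute $w^\theta$ for $w$ in the $\Px$-integral defining $\Ex_TF(x)$. Restrict the integral to good $w$ and $h\in\mathcal B$, and use \eqref{fibre}. For each deterministic $\theta\in\Theta_n$ we obtain
\begin{equation}\label{key}
\Ex_TF(x)\ge(1-CT^{-1/2})\,\EE\Bigl[e^{-S(\theta)}\bigl(\Ex'F(R^\theta+G_w)-CT^{-1/2}\bigr)^+\Bigr].
\end{equation}
With $F=1$, Jensen's inequality gives
\begin{equation}\label{jensen}
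\EE\,S(\theta)\ge-CT^{-1/2}.
\end{equation}

\textbf{Step 2: the stability inequality.} From now on $w$ is good. We transport $\alpha,\alpha^*$ and $\Pi$ by the map $(t,z)\mapsto(t,z+h(0)_t-z_0)$, keeping the notation. The constant $z_0$ is chosen so that afterwards $\int z\,d\alpha=0$. The measures now live near the path $\tilde R:=R-z_0$, in the region $|z|\le3K$. Put
\[
\mu(I):=\int_{I\times\mathbb C}z\,d\alpha,\qquad\mu^*(I):=\int_{I\times\mathbb C}z\,d\alpha^* .
\]
In the new coordinates $g_t$ reads $z\mapsto U_tz+\kappa_t$, where $\kappa:=w^\theta+h-U\tilde R$. As $h$ runs over $\Hs_n$, the function $\kappa$ runs, modulo constants, over the solutions of
\begin{equation}\label{adm}
\dot\kappa=-i\dot\theta U\tilde R+\dot k,\qquad k\in\Hs_n .
\end{equation}
We call such $\kappa$ \emph{admissible} for $\theta$. Direct expansion gives
\[
\tfrac12\bigl(|U_tz'-U_sz+\kappa_t-\kappa_s|^2-|z'-z|^2\bigr)=\Psi_{\theta,\kappa}-\sin(\theta_t-\theta_s)\,z\cdot iz'+(z'-z)\cdot\int_s^t\bar U_v\dot\kappa_v\,dv,
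\]
where
\[
\Psi_{\theta,\kappa}:=(1-\cos(\theta_t-\theta_s))\,z\cdot z'+\int_s^t\bigl[(U_t-U_v)z'-(U_s-U_v)z\bigr]\cdot\dot\kappa_v\,dv+\tfrac12|\kappa_t-\kappa_s|^2 .
\]
By \eqref{adm}, $\bar U\dot\kappa$ is the sum of $-i\dot\theta\tilde R$ and the derivative of an element of $\Hs_n$. The latter contributes nothing after integration against $\Pi$, because $h(0)$ is a minimiser. The remaining terms other than $\Psi$ are odd in $\theta$ and do not depend on $k$. With $\W(\theta,\kappa):=\int\Psi_{\theta,\kappa}\,d\Pi$, it follows that for any $\kappa^\pm$ admissible for $\pm\theta$,
\begin{equation}\label{pm}
S(\theta)+S(-\theta)=\sum_\pm\Bigl(\W(\pm\theta,\kappa^\pm)-\tfrac12Q(\kappa^\pm-\kappa^\pm_*)\Bigr),\qquad\kappa^\pm_*:=R^{\pm\theta}-e^{\pm i\theta}\tilde R .
\end{equation}

Next we remove the block structure. Let $\theta$ and $\kappa$ be arbitrary functions with Lipschitz constants at most $M:=n^{1/100}$. Choose $\theta_n\in\Theta_n$, and $\kappa_n$ admissible for $\theta_n$, that agree with them at the points $j/n$. Then $|\dot\theta_n|\le2M$ and $|\dot\kappa_n|\le CMK$, and
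\[
|\Psi_{\theta_n,\kappa_n}|+|\Psi_{\theta,\kappa}|\le CM^2K^2(t-s)^2,\qquad|\Psi_{\theta_n,\kappa_n}-\Psi_{\theta,\kappa}|\le CM^2K^2(t-s)/n .
\]
To get the second bound for the middle term of $\Psi$, first replace $\kappa_n$ by $\kappa$ using $\int_s^t(U_t-U_v)\overline{\dot\kappa_v}\,dv=\int_s^t\dot U_v\overline{(\kappa_v-\kappa_s)}\,dv$ and its analogue for $U_s$. Then replace $\theta_n$ by $\theta$. Integrating these bounds gives
\begin{equation}\label{approx}
\W(\theta_n,\kappa_n)=\overline\W(\theta,\kappa)+O(n^{-1/2}),\qquad\overline\W(\theta,\kappa):=\beta\int_{s<t}\frac{\Psi_{\theta,\kappa}}{(t-s)^2}\,d\alpha\,d\alpha^* .
\end{equation}
By \eqref{jensen}, \eqref{pm} and \eqref{approx},
\begin{equation}\label{stab}
\EE\bigl[\overline\W(\theta,\kappa^+)+\overline\W(-\theta,\kappa^-)\bigr]\ge-Cn^{-1/2}.
\end{equation}
Here $\theta$ is deterministic, but the $M$-Lipschitz functions $\kappa^\pm$ may depend on $w$.

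Let $\theta_t=\vartheta((t-t_0)/b)$, where $[t_0-b,t_0+b]\subset[0,1]$ and $b\ge n^{-1/500}$. Let $\kappa^0_t:=b^{-1}\int_0^t\theta$, which vanishes outside this interval. By \eqref{flat} and scaling,
\[
\iint_{s<t}\frac{(\kappa^0_t-\kappa^0_s)^2}{(t-s)^2}\,\lambda(ds)\lambda^*(dt)\le C_0
\]
for large $T$, with $C_0$ depending only on $\vartheta$. Define $L,\Gamma,\bar\mu$ by \eqref{LG} from the present $\lambda,\lambda^*,\mu,\mu^*$. They are now random, with $|L|+|\bar\mu|\le n^{o(1)}$.

Put $\eps:=n^{-1/6}$ and apply \eqref{stab} to $\eps\theta$ and $\kappa^\pm:=\mp i\eps(\bar\mu\theta+L\kappa^0/C_0)$. Taylor's formula gives
\[
\frac{\Psi_{\pm\eps\theta,\kappa^\pm}}{(t-s)^2}=\frac{\eps^2}2\Bigl[k_0\,(z-\bar\mu)\cdot(z'-\bar\mu)-\frac{2L}{C_0}\cdot\bigl(k_1(z'-\bar\mu)+k_2(z-\bar\mu)\bigr)+\frac{|L|^2(\kappa^0_t-\kappa^0_s)^2}{C_0^2(t-s)^2}\Bigr]
\]
up to an error $O(\eps^3M^2K^2)$. Here we used the identities
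\[
\int_s^t(\theta_t-\theta_v)\dot\theta_v\,dv=\int_s^t(\theta_v-\theta_s)\dot\theta_v\,dv=\frac{(\theta_t-\theta_s)^2}2,\qquad k_1+k_2=\frac{(\theta_t-\theta_s)(\kappa^0_t-\kappa^0_s)}{(t-s)^2}.
\]
Integrating against $\alpha\otimes\alpha^*$ and dividing by $\eps^2$, we arrive at
\begin{equation}\label{stabT}
\EE|L|^2\le C_0\,\EE\,\Gamma+n^{-1/8}.
\end{equation}

\textbf{Step 3: the remainder is small on average.} Take $\eta$ from Lemma~\ref{lrigid}, and let $\|\cdot\|$ be the $L^2$-norm under $\EE$. Put $\delta:=n^{-1/1000}$ and
\[
N:=\sup_{I\subset[0,1]}|I|^{\eta-1}\bigl(\|\mu(I)\|+\|\mu^*(I)\|\bigr).
\]
We prove by a blow-up argument that, for large $T$,
\begin{equation}\label{Nsmall}
N\le\delta^{\eta/2}.
\end{equation}

Suppose this fails along a sequence. Intervals with $|I|<\delta$ contribute at most $CK\ell\delta^\eta=o(N)$ to the supremum. So some interval $I_T$ with $|I_T|\ge\delta$ gives at least $N/2$. Change time affinely so that $I_T$ becomes $[0,1]$. Divide $\lambda,\lambda^*$ by $|I_T|$, and divide $\mu,\mu^*$ by $N|I_T|^{1-\eta}$. Then \eqref{hol} holds and
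\begin{equation}\label{nontriv}
\|\mu([0,1])\|+\|\mu^*([0,1])\|\ge1/2 .
\end{equation}
Along a subsequence, the image of $(0,1)$ converges to an interval $D$. For fixed $[t_0-b,t_0+b]\subset D$, inequality \eqref{stabT} becomes $\EE|L|^2\le C_0\EE\Gamma+o(1)$, because $n^{-1/8}/N^2\to0$.

By \eqref{flat} and the density bound $C\ell$, the rescaled $\lambda(I)$ and $\lambda^*(I)$ differ from $|I|$ by at most $o(1)\max(|I|,|I|^{1-\eta})$. This holds uniformly in $w$ and in subintervals $I$ of the rescaled domain. By the dyadic estimate, replacing $\lambda,\lambda^*$ by Lebesgue measure on $D$ changes $\EE|L|^2$ and $\EE\Gamma$ by $o(1)$.

After this replacement, both quantities are given by uniformly convergent series involving only the $L^2$ scalar products of the values of $\mu$ and $\mu^*$. By \eqref{hol}, these scalar products are locally equicontinuous functions of the endpoints of the intervals. They converge locally uniformly along a further subsequence. The limit is a positive definite kernel, so it is the Gram kernel of a Hilbert-valued pair $(\mu,\mu^*)$ on $D$. This pair satisfies \eqref{hol}, \eqref{stable} and \eqref{nontriv}.

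By Lemma~\ref{lrigid}, $\mu(I)=\mu^*(I)=a|I|$. If $D$ is unbounded, then $a=0$ by \eqref{hol}. If $D$ is bounded, then $a=0$ because $\mu(D)=0$ by the choice of $z_0$. This contradicts \eqref{nontriv} and proves \eqref{Nsmall}.

\textbf{Step 4: conclusion.} Bound \eqref{Nsmall} concerns averages weighted by the killing densities, rather than plain averages of $R$. However, it implies that a fast rotation costs almost nothing, and such a rotation averages $\tilde R$ out.

Let $m:=\lfloor n^{\eta/10^4}\rfloor$. By Parseval's identity,
\[
\frac1m\sum_{j=1}^m\sum_\pm\|e^{\pm2\pi ijt}\tilde R\|_{-\epsilon}^2=O(K^2m^{-2\epsilon})\to0 .
\]
So there is a deterministic $j\le m$ such that $\theta_t:=2\pi jt$ satisfies $\EE\|e^{\pm i\theta}\tilde R\|_{-\epsilon}^2\to0$. The dyadic estimate on the triangle $\{0\le s<t\le1\}$ and \eqref{Nsmall} give
\[
\EE\bigl|\overline\W(\pm\theta,0)\bigr|=\beta\,\EE\Bigl|\Bigl\langle\frac{1-\cos2\pi j(t-s)}{(t-s)^2},\ \mu\otimes\mu^*\Bigr\rangle\Bigr|\le Cm^4N^2\to0 .
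\]
Let $\pm\theta_n$ and $\kappa^\pm_n$ be the approximations of $\pm\theta$ and $\kappa=0$ from Step 2. Then \eqref{jensen}, \eqref{pm} and \eqref{approx} show that
\begin{equation}\label{cheap}
\EE\bigl(S(\theta_n)+S(-\theta_n)\bigr)^+\to0,\qquad\EE\,Q(\kappa^\pm_n-\kappa^\pm_*)\to0 .
\end{equation}
We have $\|\kappa_n^\pm\|_\infty+K\|\theta_n-\theta\|_\infty\le CMK/n$. Also $\|h\|_{-\epsilon}^2\le\En(h)\le CQ(h)$ on $\Hs_n$. Since $R^{\pm\theta_n}=e^{\pm i\theta_n}\tilde R+\kappa^\pm_*$, we conclude that
\begin{equation}\label{Rzero}
\EE\|R^{\pm\theta_n}\|_{-\epsilon}^2\to0 .
\end{equation}

If $h$ is smooth and $h_0=0$, its interpolant $h_n\in\Hs_n$ satisfies $\En(h-h_n)=O(1/n)$. So the orthogonal projections onto $\Hs_n$ converge strongly to the identity in the complexification of $\Hs$. Combine this with \eqref{QE} and the Hilbert--Schmidt embedding in $H^{-\epsilon}$. It follows that $G_w$ converges in law in $H^{-\epsilon}$ to $G_\infty:=(G^1+iG^2)/\sqrt\beta$, uniformly over good $w$.

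Let $F\colon H^{-\epsilon}\to[0,1]$ be $1$-Lipschitz. Average \eqref{key} over $\pm\theta_n$ and use the inequality between arithmetic and geometric means:
\[
\Ex_TF(x)\ge(1-o(1))\,\EE\Bigl[e^{-(S(\theta_n)+S(-\theta_n))/2}\Bigl(\Ex F(G_\infty)-\max_\pm\|R^{\pm\theta_n}\|_{-\epsilon}-o(1)\Bigr)^+\Bigr].
\]
By \eqref{cheap} and \eqref{Rzero}, $\liminf\Ex_TF(x)\ge\Ex F(G_\infty)$. The same bound for $1-F$ gives $\Ex_TF(x)\to\Ex F(G_\infty)$, which proves the theorem.
\end{proof}

\section{Examples}\label{s6}

\begin{example}\textit{Logarithmic correlations in the bulk.}
Let $\varphi\in C_c^\infty(\mathbb R)$ have zero integral, and put $\varphi_b(t):=b^{-1}\varphi((t-t_0)/b)$ with $t_0\in(0,1)$. The denominator in \eqref{cov} behaves like $\pi|\xi|$ at infinity, so dominated convergence gives
\[
\lim_{b\to0}\frac{\var\langle G,\varphi_b\rangle}{2\pi\nu}=\frac1{2\pi^3\nu}\iint\varphi(s)\varphi(t)\log\frac1{|t-s|}\,ds\,dt .
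\]
Away from the ends of the time interval, each coordinate of the limit is thus locally a log-correlated field with coefficient $1/(2\pi^3\nu)$.
\end{example}

\begin{example}\textit{The two ends of the path.}
Let $\varphi:=b^{-1}(\mathbf 1_{(1-b,1)}-\mathbf 1_{(0,b)})$. This function compares the mean positions during the last and the first $bT$ units of time. Now small $\xi$ dominate in \eqref{cov}, where the denominator behaves like $\pi^2\xi^2/3$. One obtains
\[
\frac{\var\langle G,\varphi\rangle}{2\pi\nu}\sim\frac3{\pi^3\nu}\log\frac1b,\qquad b\to0 .
\]
This is three times the corresponding value for two separated intervals of length $b$ in the bulk.
\end{example}

\end{document}
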